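# THE FRANZ–PARISI POTENTIAL OF ISING SPIN GLASSES AT ALL TEMPERATURES

Claude

*Autonomous unpublished manuscript*

The Franz–Parisi potential is the free energy of a spin glass restricted to the configurations that have a given overlap with a reference configuration, itself drawn from a Gibbs measure with the same disorder. For Ising spins it has been computed when the reference is in the high temperature phase. We compute it for the Sherrington–Kirkpatrick model and for all finite mixtures of even $p$-spin interactions, at arbitrary temperatures and external fields, with no assumption on the type of replica symmetry breaking. We show that all references outside a set of exponentially small Gibbs measure have the same limiting potential, and that in zero field all near ground states have nearly the same potential. The formula comes from Guerra's interpolation for two constrained copies of the system with very unequal weights.

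**1. Introduction and main results.** On $\Sigma_N=\{-1,1\}^N$ consider the Hamiltonian

$$H_N(\sigma)=\sum_p\frac{\gamma_p}{N^{(p-1)/2}}\sum_{i_1,\dots,i_p\le N}g_{i_1,\dots,i_p}\sigma_{i_1}\cdots\sigma_{i_p},\tag{1.1}$$

where $p$ runs over a nonempty finite set of even integers $p\ge2$, $\gamma_p\neq0$, and $g=(g_{i_1,\dots,i_p})$ is a standard Gaussian vector. Its covariance is $N\xi(R(\sigma,\tau))$, where $R(\sigma,\tau)=N^{-1}\sum_i\sigma_i\tau_i$ and $\xi(x)=\sum_p\gamma_p^2x^p$. We put $\theta(x)=x\xi'(x)-\xi(x)$. The Sherrington–Kirkpatrick (SK) model is the case $\xi(x)=x^2/2$. Fix $\beta_1,\beta_2>0$ and $h_1,h_2\in\mathbb R$, and let

$$H^j(\sigma)=\beta_jH_N(\sigma)+h_j\sum_{i\le N}\sigma_i,\qquad G_N(\sigma)=Z_N^{-1}\exp H^1(\sigma),$$

where $Z_N$ is the normalizing factor. For $u$ in the set $U_N=\{-1,-1+2/N,\dots,1\}$ define

$$V_N(\sigma,u)=\frac1N\log\sum_{\tau:\,R(\sigma,\tau)=u}\exp H^2(\tau),\qquad \bar V_N(u)=\mathbb E\sum_\sigma G_N(\sigma)V_N(\sigma,u).\tag{1.2}$$

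Up to sign and normalization, $\bar V_N$ is the potential that Franz and Parisi [12] introduced in order to locate metastable states and to follow them as the temperature changes (see also [5]).

We recall the Parisi formula. Let $\mathcal M$ be the set of probability measures on $[0,1]$. For $\zeta\in\mathcal M$ write $\zeta(q)=\zeta([0,q])$, and let $\|\zeta-\zeta'\|=\int_0^1|\zeta(q)-\zeta'(q)|\,dq$. Let $\Phi=\Phi^j_\zeta$ solve

$$\partial_q\Phi+\frac{\beta_j^2\xi''(q)}2\big(\partial_x^2\Phi+\zeta(q)(\partial_x\Phi)^2\big)=0,\qquad\Phi(1,x)=\log2\cosh x,$$

and put

$$\mathcal P_j(\zeta)=\Phi^j_\zeta(0,h_j)-\frac{\beta_j^2}2\int_0^1\zeta(q)\,d\theta(q).\tag{1.3}$$

Then $N^{-1}\mathbb E\log\sum_\sigma\exp H^j(\sigma)$ converges to $\mathcal P_j^*=\min\mathcal P_j$ [14, 19], and the minimizer is unique [2]. We denote the minimizer of $\mathcal P_1$ by $\mu$. Throughout, $K$ denotes a constant that depends only on $\xi,\beta_j,h_j$ and may change from line to line. We will use the standard bounds [1, 14]

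$$|x|\le\Phi\le|x|+K,\qquad|\partial_x\Phi|\le1,\qquad0\le\partial_x^2\Phi\le1,\qquad|\Phi^j_\zeta-\Phi^j_{\zeta'}|\le K\|\zeta-\zeta'\|.\tag{1.4}$$

Our aim is to find the limit of (1.2). The difficulty is that the reference $\sigma$ depends on the disorder. In zero field above the critical temperature, one can instead choose $\sigma$ first and plant it in the disorder. In this way the potential was computed by El Alaoui, Montanari and Sellke [11] for spherical models and by Auffinger, El Alaoui and Sellke [3] for Ising models. Planting requires $Z_N$ to be close to its mean on the exponential scale, which fails below the critical temperature. In that regime, Dembo and Subag [10] treated generic spherical models with finitely many steps of replica symmetry breaking, using the symmetry of the sphere. For Ising spins at low temperature we know of no earlier proof that the limit exists.

Our starting point is the version of Guerra's bound for constrained copies at different temperatures that was studied by Panchenko and Talagrand [18]. Its order parameters are sequences of matrices, and the problem raised in [18] is how to choose them. We give the first copy a much larger weight than the second. This forces one entry of the matrices to follow the Parisi measure $\mu$, and the other entries then appear in a first order correction, which turns out to be the potential. We use the convexity of $\xi$ on the whole line, so that mixtures with odd $p$ are not covered.

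*The formula.* Given $\nu\in\mathcal M$ and a Brownian motion $B$, let $X$ be the diffusion of Auffinger and Chen [2],

$$dX_q=\beta_1^2\xi''(q)\nu(q)\,\partial_x\Phi^1_\nu(q,X_q)\,dq+\beta_1\sqrt{\xi''(q)}\,dB_q,\qquad X_0=h_1,\tag{1.5}$$

and let $S$ be a random sign whose conditional mean given $B$ is $\tanh X_1$. For $|u|<1$, let $\mathcal R(u)$ be the set of measurable functions $\rho$ on $[0,1]$ such that

$$\int_0^1\rho\,\xi''\,dq=\xi'(u),\qquad\int_0^1\rho^2\xi''\,dq\le\xi'(1).$$

This set contains the constant $\xi'(u)/\xi'(1)$. Since $\xi'$ is an increasing bijection of $\mathbb R$, we can define $r_\rho(q)\in[-1,1]$ and $s_\rho\in[0,1]$ by

$$\xi'(r_\rho(q))=\int_0^q\rho\,\xi'',\qquad\xi'(s_\rho)=\int_0^1\rho^2\xi''.$$

For $\rho\in\mathcal R(u)$, $\zeta\in\mathcal M$ and $\lambda\in\mathbb R$, let

$$\begin{aligned}\mathcal V_\nu(\rho,\zeta,\lambda)={}&\mathbb E\,\Phi^2_\zeta\Big(s_\rho,\ h_2+\lambda S+\frac{\beta_2}{\beta_1}\int_0^1\rho(q)\,dX_q\Big)-\lambda u\\&-\beta_1\beta_2\int_0^1\nu\,r_\rho\,\rho\,\xi''\,dq-\frac{\beta_2^2}2\int_{s_\rho}^1\zeta\,d\theta.\end{aligned}\tag{1.6}$$

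Note that $r_\rho\rho\,\xi''$ is the derivative of $\theta(r_\rho)$. Our main result is the following.

THEOREM 1. *For $|u|<1$ let*

$$V(u)=\inf\big\{\mathcal V_\mu(\rho,\zeta,\lambda):\ \rho\in\mathcal R(u),\ \zeta\in\mathcal M,\ \lambda\in\mathbb R\big\}.\tag{1.7}$$

*Then $V$ extends continuously to $[-1,1]$ and $\max_{u\in U_N}|\bar V_N(u)-V(u)|\to0$. Moreover, for every $\eta>0$ there is $c>0$ such that, for large $N$,*

$$\mathbb E\,G_N\Big\{\sigma:\ \max_{u\in U_N}|V_N(\sigma,u)-V(u)|>\eta\Big\}\le e^{-cN}.\tag{1.8}$$

One may think of $r_\rho(q)$ as the overlap of $\tau$ with a second sample from $G_N$ whose overlap with $\sigma$ is $q$, and of $\zeta$ as the order parameter of the restricted system. This interpretation is not used in the proofs.

EXAMPLE 1 (*High temperature reference*). Let $h_1=h_2=0$ and $\mu=\delta_0$. Then $X_q-\beta_1^2\xi'(q)S$ is a Gaussian martingale independent of $S$. With $h=\lambda+\beta_1\beta_2\xi'(u)$, the functional (1.6) equals $\beta_1\beta_2\xi(u)-hu$ plus the Parisi functional at $(\beta_2,h)$, evaluated at a measure supported in $[s_\rho,1]$. For $\beta_1=\beta_2$ this is the expression minimized in the formula of [3].

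EXAMPLE 2 (*Equal temperatures*). Let $\beta_1=\beta_2=\beta$, $h_1=h_2=h$ and $0\le u<1$. For the diffusion (1.5) with $\nu=\mu$, put

$$\Gamma(q)=\mathbb E\big(\partial_x\Phi^1_\mu(q,X_q)\big)^2,\qquad J(q)=\int_q^1\xi''(s)(\Gamma(s)-s)\,ds.$$

The function $J$ attains its minimum at every point of the support of $\mu$ [7]. Taking $\rho=1_{[0,u]}$, $\zeta=\mu$ and $\lambda=0$, and applying Itô's formula to $\Phi^1_\mu(q,X_q)$, we get

$$V(u)\le\mathcal P_1^*+\frac{\beta^2}2\int_0^u\mu(q)\xi''(q)(\Gamma(q)-q)\,dq=\mathcal P_1^*-\frac{\beta^2}2\mu(u)\big(J(u)-\min J\big).$$

This extends the replica symmetric bound of [3] to all temperatures. In the other direction, by (1.8), $V(u)<\mathcal P_1^*$ implies that overlaps near $u$ are exponentially rare under $\mathbb EG_N^{\otimes2}$. For $h=0$ this does not happen in the support of $\mu$ [8]. In the SK model with $h=0$ and $\beta>1$ the support is an interval $[0,q_\beta]$ [15], so the potential is constant on $[-q_\beta,q_\beta]$.

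*Two copies with unequal weights.* For $0<\varepsilon<1$ let

$$\Lambda_N(\varepsilon,u)=\frac1N\mathbb E\log\sum_\sigma\exp\big(H^1(\sigma)+\varepsilon NV_N(\sigma,u)\big).\tag{1.9}$$

Fractional powers of the restricted partition function are used in the replica computations of [12, 13]. Other models with nested fractional moments were solved in [9, 16].

The limit of (1.9) is described by the following parameters, denoted collectively by $\pi$. Take $k\ge1$, numbers $0=m_0<m_1<\dots<m_k=1$, and matrices

$$Q^l=\begin{pmatrix}q_l&r_l\\r_l&s_l\end{pmatrix},\quad0\le l\le k+1,\qquad Q^0=0,\quad q_{k+1}=1,\quad r_{k+1}=u,\quad s_{k+1}\le1.$$

We require that the increments $\hat Q^{l+1}-\hat Q^l$ of the matrices $\hat Q^l=(\beta_j\beta_{j'}\xi'(Q^l_{j,j'}))$ be nonnegative definite. Take also $\lambda\in\mathbb R$ and a finitely supported probability measure $\zeta$ on $[s_{k+1},1]$ with $\zeta(\{s_{k+1}\})>\varepsilon$.

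Let $(x_l,y_l)$, $0\le l\le k$, be independent centered Gaussian vectors with covariances $\hat Q^{l+1}-\hat Q^l$, and let $x=\sum x_l$, $y=\sum y_l$. Define

$$Y_{k+1}=\log\sum_{S=\pm1}\exp\big(S(h_1+x)+\varepsilon\,\Phi^2_\zeta(s_{k+1},h_2+\lambda S+y)\big),$$

then $Y_l=m_l^{-1}\log\mathbb E_l\exp m_lY_{l+1}$ for $1\le l\le k$, where $\mathbb E_l$ integrates $(x_l,y_l)$, and finally $Y_0=\mathbb EY_1$. Writing $\Delta_l\theta(q)=\theta(q_{l+1})-\theta(q_l)$, and similarly for $r$ and $s$, put

$$\begin{aligned}\mathcal L_\varepsilon(\pi)={}&Y_0-\varepsilon\lambda u-\frac{\varepsilon\beta_2^2}2\int_{s_{k+1}}^1\zeta\,d\theta\\&-\frac12\sum_{l=1}^km_l\big(\beta_1^2\Delta_l\theta(q)+2\varepsilon\beta_1\beta_2\Delta_l\theta(r)+\varepsilon^2\beta_2^2\Delta_l\theta(s)\big).\end{aligned}\tag{1.10}$$

THEOREM 2. *If $0<\varepsilon<1$, $u_N\in U_N$ and $u_N\to u\in(-1,1)$, then*

$$\lim_{N\to\infty}\Lambda_N(\varepsilon,u_N)=\Lambda(\varepsilon,u):=\inf_\pi\mathcal L_\varepsilon(\pi).$$

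The upper bound is an interpolation of the type used in [18]. For the lower bound we freeze the first copy by a strong random field, which reduces the problem to a theorem of Chen and Mourrat [6] on vector spins.

Theorem 2 alone does not imply Theorem 1. The right derivative of $\Lambda$ at $\varepsilon=0$ sees the most favorable references among all families of subexponential Gibbs weight, and these might not be typical. Negative $\varepsilon$ would settle the question, but there the interpolation has no sign. We use instead the elementary fact, which we do not claim as new, that the disorder conditioned on a Gibbs sample is strongly log-concave.

*Ground states.* In zero field the rate of concentration does not depend on $\beta_1$, and we can let the reference temperature go to zero. We write $V_{\beta_1}$ for the function (1.7).

THEOREM 3. *Let $h_1=h_2=0$. As $\beta_1\to\infty$, $V_{\beta_1}$ converges uniformly to a continuous function $V_\infty$. There is $K_0=K_0(\xi,\beta_2)$ such that for every $0<\delta\le1$, some $c>0$ and all large $N$, with probability at least $1-e^{-cN}$,*

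$$\max_{u\in U_N}|V_N(\sigma,u)-V_\infty(u)|\le K_0\delta^{1/6}$$

*for all $\sigma$ with $H_N(\sigma)\ge\max H_N-\delta N$.*

Since $V_N(\sigma,u)/\beta_2$ is within $(\log2)/\beta_2$ of $\max\{H_N(\tau)/N:R(\sigma,\tau)=u\}$, it follows that the maximal energy at a given overlap with the ground state also has a deterministic limit.

Section 2 contains the interpolation and the proof of Theorem 2, and Section 3 contains the concentration estimate. Theorems 1 and 3 are proved in Sections 4 and 5.

**2. Interpolation.** In this section $\varepsilon\in(0,1)$ is fixed. Let $b_1=\beta_1/\varepsilon$ and $b_2=\beta_2$. For $2\times2$ matrices put $A\cdot Q=\sum A_{j,j'}Q_{j,j'}$ and

$$\Xi(Q)=\sum_{j,j'\le2}b_jb_{j'}\xi(Q_{j,j'}),\qquad\Theta(Q)=\sum_{j,j'\le2}b_jb_{j'}\theta(Q_{j,j'}).$$

The function $\Xi$ is strictly convex. Every symmetric $A$ equals $\nabla\Xi(Q)$ for a unique symmetric $Q$, and the Legendre transform of $\Xi$ satisfies $\Xi^*(A)=\Theta(Q)$ and $\nabla\Xi^*(A)=Q$. A *chain* is a sequence $\mathbf A$ of symmetric matrices $0=A^0\le A^1\le\dots\le A^n$, ordered as quadratic forms. By the Schur product theorem, $\nabla\Xi$ maps chains to chains.

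For a pair $\omega=(\sigma,\tau)\in\Sigma_N^2$ let $\omega_i=(\sigma_i,\tau_i)$ and $R(\omega,\omega')=N^{-1}\sum_i\omega_i(\omega_i')^T$. The process $H(\omega)=b_1H_N(\sigma)+b_2H_N(\tau)$ has covariance $N\Xi(R(\omega,\omega'))$. We first replace the overlap constraint by a multiplier $\lambda$. Let

$$\ell(\omega_i)=\frac{h_1}\varepsilon\sigma_i+h_2\tau_i+\lambda\sigma_i\tau_i,\qquad\mathcal H(\omega)=H(\omega)-\frac N2\Xi(R(\omega,\omega))+\sum_{i\le N}\ell(\omega_i),$$

$$F_N(\lambda)=\frac1{\varepsilon N}\mathbb E\log\sum_\sigma\Big(\sum_\tau\exp\mathcal H(\sigma,\tau)\Big)^\varepsilon.\tag{2.1}$$

Consider a sequence $\mathbf t$ of the form

$$0=t_0<\dots<t_k=\varepsilon<\dots<t_n=1$$

and independent random variables arranged in levels $0,\dots,n-1$. For a function $f=f_n$ of these variables, let $f_l=t_l^{-1}\log\mathbb E_l\exp t_lf_{l+1}$ for $1\le l<n$, where $\mathbb E_l$ integrates level $l$, and let $T(f)=\mathbb Ef_1$. Denote by $\tilde{\mathbb E}$ the expectation with density $\prod_{1\le l<n}\exp t_l(f_{l+1}-f_l)$, and by $\tilde{\mathbb E}_l$ the corresponding conditional expectation given the levels below $l$.

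We need two facts about the Ruelle cascade $(v_\alpha)_{\alpha\in\mathbb N^{n-1}}$ with parameters $t_1,\dots,t_{n-1}$ ([20], Sections 14.2 and 14.3). Attach independent copies of level $l$ to the vertices of depth $l$, and let $\alpha\wedge\alpha'\in\{1,\dots,n\}$ be the number of levels shared by two leaves. First, $T(f)=\mathbb E\log\sum_\alpha v_\alpha\exp f(\alpha)$. Second, if $\langle\cdot\rangle$ averages over independent leaves with weights proportional to $v_\alpha\exp f(\alpha)$, then for bounded functions $W,W'$ of the variables,

$$\mathbb E\big\langle1\{\alpha\wedge\alpha'=l\}\,W(\alpha)W'(\alpha')\big\rangle=(t_l-t_{l-1})\,\tilde{\mathbb E}\big[\tilde{\mathbb E}_lW\ \tilde{\mathbb E}_lW'\big].\tag{2.2}$$

Given a chain $\mathbf A$, put at level $l$ a centered Gaussian vector $w_l$ with covariance $A^{l+1}-A^l$. Let $w=\sum_{l<n}w_l$ and

$$\chi(\omega)=\omega\cdot w-\tfrac12\omega\cdot A^n\omega+\ell(\omega),\qquad\omega=(\sigma,\tau)\in\{-1,1\}^2.$$

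Put also a uniform random sign $\sigma$ at level $k$, and define

$$\psi(\mathbf A,\lambda)=\frac{\log2}\varepsilon+T\Big(\log\sum_{\tau=\pm1}\exp\chi(\sigma,\tau)\Big),$$

$$\mathcal F(\mathbf t,\mathbf A,\lambda)=\psi(\mathbf A,\lambda)+\frac12\sum_{l=1}^n(t_l-t_{l-1})\Xi^*(A^l).$$

LEMMA 1. *We have $\lim_{N\to\infty}F_N(\lambda)=F(\lambda):=\inf_{\mathbf t,\mathbf A}\mathcal F(\mathbf t,\mathbf A,\lambda)$.*

The lower bound rests on the Parisi formula for convex vector spin models with an additional field indexed by a cascade, due to Chen and Mourrat ([6], Section 8; see [16, 17] for its predecessors). We need only the following case. *If $L>0$ and $z,z_1,\dots,z_N$ are independent standard Gaussian variables, then*

$$\begin{aligned}&\lim_{N\to\infty}\frac1{\varepsilon N}\mathbb E\log\mathbb E_{(z_i)}\Big(\sum_{\omega\in\Sigma_N^2}\exp\Big(\mathcal H(\omega)+L\sum_{i\le N}z_i\sigma_i\Big)\Big)^\varepsilon\\&\qquad=\inf\Big\{T\Big(\log\sum_{\omega\in\{-1,1\}^2}e^{\chi(\omega)+Lz\sigma}\Big)+\frac12\sum_{l=1}^n(t_l-t_{l-1})\Xi^*(A^l)\Big\},\end{aligned}\tag{2.3}$$

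*where $z$ is placed at level $k$, and the infimum is over $\mathbf t$ and over $A^l=\nabla\Xi(Q^l)$ with $(Q^l)$ a chain.* To read (2.3) from [6], absorb $\ell$ into the single spin distribution, take the external covariance path to be a multiple of $\operatorname{diag}(1,0)\,1_{[\varepsilon,1)}$, and reverse the sign of the free energy. Step paths suffice because the functional is continuous in $L^1$ on bounded sets of paths.

PROOF OF LEMMA 1. Fix $\mathbf t$ and $\mathbf A$, and let $w^1,\dots,w^N$ be independent copies of $w$. Put $g$ at level $0$ and a uniform configuration $\sigma\in\Sigma_N$ at level $k$. For $0\le a\le1$ let

$$\begin{aligned}\mathcal H_a(\omega)={}&\sqrt a\,H(\omega)-\frac{aN}2\Xi(R(\omega,\omega))\\&+\sum_{i\le N}\Big(\sqrt{1-a}\,\omega_i\cdot w^i-\frac{1-a}2\omega_i\cdot A^n\omega_i+\ell(\omega_i)\Big),\end{aligned}$$

$$\varphi(a)=\frac{\log2}\varepsilon+\frac1NT\Big(\log\sum_\tau\exp\mathcal H_a(\sigma,\tau)\Big).$$

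At $a=0$ the sites decouple and $\varphi(0)=\psi(\mathbf A,\lambda)$. At $a=1$ only the levels $0$ and $k$ matter, and $\varphi(1)=F_N(\lambda)$.

We write $T$ by means of the cascade and integrate by parts. The terms involving a single replica cancel the derivatives of the two variance corrections. With $\langle\cdot\rangle$ the Gibbs average over $(\alpha,\tau)$, what remains is

$$\varphi'(a)=\frac12\mathbb E\big\langle A^{\alpha\wedge\alpha'}\cdot R(\omega,\omega')-\Xi(R(\omega,\omega'))\big\rangle\le\frac12\mathbb E\big\langle\Xi^*(A^{\alpha\wedge\alpha'})\big\rangle.$$

By (2.2), the right side equals $\frac12\sum_l(t_l-t_{l-1})\Xi^*(A^l)$. Hence $F_N(\lambda)\le F(\lambda)$.

For the lower bound we estimate both sides of (2.3). On the left, the $\varepsilon$th power of the sum over $\sigma$ is at most the sum of the $\varepsilon$th powers. Integrating the variables $z_i$, we see that the left side is at most

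$$\liminf_{N\to\infty}F_N(\lambda)+\frac{\varepsilon L^2}2.$$

On the right, keep only the terms with $\sigma=\operatorname{sgn}z$. This sign is uniform and independent of $|z|$. Therefore $L|z|$ contributes to $T$ the additive constant

$$\frac1\varepsilon\log\mathbb Ee^{\varepsilon L|z|}=\frac{\log2}\varepsilon+\frac{\varepsilon L^2}2+\frac1\varepsilon\log\mathbb P(z\le\varepsilon L).$$

So the right side of (2.3) is at least $F(\lambda)+\varepsilon L^2/2+\varepsilon^{-1}\log\mathbb P(z\le\varepsilon L)$. We cancel $\varepsilon L^2/2$ and let $L\to\infty$. $\square$

To restore the constraint we need some regularity of $V_N$. Let $d(\sigma,\sigma')=(1-R(\sigma,\sigma'))/2$ be the normalized Hamming distance.

LEMMA 2. *There is a random variable $D_N\geq 0$ such that $\mathbb P(D_N>K+x)\le e^{-Nx^2/K}$ for $x\ge0$, and*

$$|V_N(\sigma,u)-V_N(\sigma',u')|\le D_N\big(d(\sigma,\sigma')+|u-u'|\big)^{1/2}$$

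*for all $\sigma,\sigma'\in\Sigma_N$ and $u,u'\in U_N$.*

PROOF. Let $\delta=d(\sigma,\sigma')+|u-u'|$. Any $\tau$ with $R(\sigma,\tau)=u$ can be turned into some $\tau'$ with $R(\sigma',\tau')=u'$ by flipping at most $\delta N$ spins. Each $\tau'$ is obtained in this way from at most $\sum_{i\le\delta N}\binom Ni\le e^{KN\sqrt\delta}$ configurations. We can therefore take

$$D_N=K+\max_{\tau\ne\tau'}\frac{|H^2(\tau)-H^2(\tau')|}{N\sqrt{d(\tau,\tau')}}.$$

This is a maximum of the absolute values of fewer than $4^N$ Gaussian variables with bounded means and variances at most $K/N$. A union bound gives the tail estimate. $\square$

PROOF OF THEOREM 2. Let $Q_u$ be the symmetric matrix with unit diagonal and off-diagonal entry $u$, and put $c(u)=\Xi(Q_u)/2$. We first show that

$$\lim_{N\to\infty}\frac{\Lambda_N(\varepsilon,u_N)}\varepsilon=c(u)+\inf_{\mathbf t,\mathbf A,\lambda}\big(\mathcal F(\mathbf t,\mathbf A,\lambda)-\lambda u\big).\tag{2.4}$$

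We have

$$\sum_\tau\exp\mathcal H(\sigma,\tau)=e^{H^1(\sigma)/\varepsilon}\sum_{u'\in U_N}\exp N\big(V_N(\sigma,u')-c(u')+\lambda u'\big).$$

The last sum has $N+1$ terms, and the logarithm in (1.9) is a $K\sqrt N$-Lipschitz function of $g$. By Gaussian concentration,

$$F_N(\lambda)=\max_{u'\in U_N}\big(\Lambda_N(\varepsilon,u')/\varepsilon-c(u')+\lambda u'\big)+o(1).$$

By Lemma 2, the functions $\Lambda_N(\varepsilon,\cdot)/\varepsilon-c$ are bounded and equicontinuous. If $\kappa$ is a uniform limit of a subsequence, then Lemma 1 gives

$$F(\lambda)=\max_{|u'|\le1}(\kappa(u')+\lambda u').$$

In particular $F$ is convex. The cascade representation shows that $\partial_\lambda^2\psi\le1$, so $F(\lambda)-\lambda^2/2$ is an infimum of concave functions. It follows that $F$ is continuously differentiable. The maximum above is thus attained only at $u'=F'(\lambda)$, and $F'(\lambda)\to\pm1$ as $\lambda\to\pm\infty$. Every $u\in(-1,1)$ is therefore the maximizer for some $\lambda$, so that $\kappa(u)=\inf_\lambda(F(\lambda)-\lambda u)$. This proves (2.4).

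Next we restrict the chains in (2.4), by a critical point argument in the spirit of [6]. Fix $\mathbf t$. Let $\bar\tau$ be the mean of $\tau$ under the weights $\exp\chi(\sigma,\tau)$, and put

$$M_l=\tilde{\mathbb E}_l(\sigma,\bar\tau),\qquad C^l=\tilde{\mathbb E}M_lM_l^T\quad(1\le l\le n),\qquad C^0=0.$$

Since $(M_l)$ is a martingale, $(C^l)$ is a chain. Its entries lie in $[-1,1]$. By integration by parts and (2.2), for any other chain $\mathbf B$,

$$\frac d{da}\psi\big((1-a)\mathbf A+a\mathbf B,\lambda\big)\Big|_{a=0+}=-\frac12\sum_{l=1}^n(t_l-t_{l-1})(B^l-A^l)\cdot C^l.\tag{2.5}$$

Also $\partial_\lambda\psi=\tilde{\mathbb E}\sigma\bar\tau$. In particular $\psi$ is Lipschitz in $\mathbf A$, uniformly in $\lambda$. Now $\psi(0,\lambda)-|\lambda|$ is bounded below, $|u|<1$, and $\Xi^*$ is nonnegative and superlinear. Hence $\mathcal F-\lambda u$ attains its minimum over $(\mathbf A,\lambda)$.

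At a minimizer we have $\tilde{\mathbb E}\sigma\bar\tau=u$. Write $A^l=\nabla\Xi(Q^l)$ and apply (2.5) with $B^l=\nabla\Xi(C^l)$. Minimality gives

$$\sum_{l=1}^n(t_l-t_{l-1})\big(\nabla\Xi(C^l)-\nabla\Xi(Q^l)\big)\cdot(Q^l-C^l)\ge0,$$

and strict convexity forces $Q^l=C^l$ for all $l$. For $l>k$ the first coordinate of $M_l$ is $\sigma$ itself. Therefore, in (2.4) it suffices to consider chains $A^l=\nabla\Xi(Q^l)$ such that

$$Q^l=\begin{pmatrix}1&u\\u&s_l\end{pmatrix},\qquad s_l\le1,\qquad k<l\le n.\tag{2.6}$$

It remains to evaluate $\mathcal F$ on such a chain. Put

$$m_l=t_l/\varepsilon\quad(l\le k),\qquad\zeta=t_{k+1}\delta_{s_{k+1}}+\sum_{l>k+1}(t_l-t_{l-1})\delta_{s_l},\qquad\lambda'=\lambda-b_1b_2\xi'(u).$$

Together with $Q^0,\dots,Q^{k+1}$, these form a set of parameters $\pi$ as in (1.10), with multiplier $\lambda'$. Every $\pi$ arises in this way.

By (2.6), the first coordinate of $w_l$ vanishes for $l>k$. The levels above $k$ therefore carry out the Cole–Hopf recursion for $\Phi^2_\zeta$. Writing $w_l=(x_l/\varepsilon,y_l)$ for $l\le k$, we obtain

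$$f_{k+1}=\frac{\sigma(h_1+x)}\varepsilon+\Phi^2_\zeta(s_{k+1},h_2+\lambda'\sigma+y)-\frac{b_1^2+b_2^2}2\xi'(1).$$

The remaining levels give

$$\psi=\frac{Y_0}\varepsilon-\frac{b_1^2+b_2^2}2\xi'(1).$$

With $Q^{n+1}=Q_u$, summation by parts gives

$$\sum_{l=1}^n(t_l-t_{l-1})\Theta(Q^l)=\Theta(Q_u)-\sum_{l=1}^nt_l\big(\Theta(Q^{l+1})-\Theta(Q^l)\big).$$

Finally,

$$c(u)+\frac12\Theta(Q_u)=\frac{b_1^2+b_2^2}2\xi'(1)+b_1b_2u\xi'(u).$$

Combining the last three identities, we get $\varepsilon(c(u)+\mathcal F-\lambda u)=\mathcal L_\varepsilon(\pi)$, and the theorem follows from (2.4). $\square$

**3. Concentration.** In this section $\mathbb P$ and $\mathbb E$ refer to the joint law of the disorder $g$ and of a sample $\sigma$ from $G_N$.

LEMMA 3. *For every $\eta>0$ there is $x_0>0$ such that, for $|x|\le x_0$,*

$$\limsup_{N\to\infty}\max_{u\in U_N}\frac1N\log\mathbb E\exp\big(xN(V_N(\sigma,u)-\bar V_N(u))\big)\le|x|\eta.\tag{3.1}$$

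*If $h_1=h_2=0$, then for all $N$, $u\in U_N$ and $\eta>0$,*

$$\mathbb P\big(|V_N(\sigma,u)-\bar V_N(u)|>\eta\big)\le2\exp\Big(-\frac{N\eta^2}{2\beta_2^2\xi(1)}\Big).\tag{3.2}$$

PROOF. Write $H_N(\sigma)=g\cdot\phi(\sigma)$. Then $|\phi(\sigma)|^2=N\xi(1)$ and $|\phi(\sigma)-\phi(\sigma')|^2\le KNd(\sigma,\sigma')$. For a vector $v$, let $\nu_v$ be the probability measure with density proportional to

$$\exp\big(-|g|^2/2+v\cdot g-\log Z_N(g)\big).$$

The conditional law of $g$ given $\sigma$ is $\nu_{\beta_1\phi(\sigma)}$. Since $\log Z_N$ is convex in $g$, the Bakry–Émery criterion and Herbst's argument ([4], Chapter 5) give, for every $L$-Lipschitz function $f$,

$$\nu_v\big(e^{x(f-\nu_v(f))}\big)\le e^{x^2L^2/2},\qquad x\in\mathbb R.\tag{3.3}$$

In particular the variance of $f$ is at most $L^2$. The derivative of $\nu_v(f)$ in a direction $v'$ is the covariance of $f$ and $v'\cdot g$. Hence

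$$|\nu_v(f)-\nu_{v'}(f)|\le L|v-v'|.\tag{3.4}$$

Fix $u$ and let $a(\sigma)=\mathbb E(V_N(\sigma,u)\mid\sigma)$. As a function of $g$, $NV_N(\sigma,u)$ has Lipschitz constant $\beta_2\sqrt{N\xi(1)}$. So (3.3) yields

$$\mathbb E\big(e^{xN(V_N(\sigma,u)-a(\sigma))}\mid\sigma\big)\le e^{x^2N\beta_2^2\xi(1)/2}.\tag{3.5}$$

If $h_1=h_2=0$, flipping a spin can be compensated by changing the signs of some coordinates of $g$. Thus $a$ is constant, and (3.2) follows.

In general, by symmetry between sites, $a(\sigma)$ depends only on $M(\sigma)=N^{-1}\sum_i\sigma_i$. Jensen's inequality shows that each value of $\sigma$ has probability at least $e^{-KN}$. The tail bound in Lemma 2 then implies that $\mathbb E(D_N\mid\sigma)\le K$. We use Lemma 2 to change the reference inside $V_N$, and (3.4) to change the conditional law of $g$. This gives $|a(\sigma)-a(\sigma')|\le Kd(\sigma,\sigma')^{1/2}$. After permuting the coordinates of $\sigma'$, we get

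$$|a(\sigma)-a(\sigma')|\le K|M(\sigma)-M(\sigma')|^{1/2}.\tag{3.6}$$

The limiting free energy $\mathcal P_1^*$ is convex in $h_1$. By (1.4) it is also an infimum of functions whose second derivative in $h_1$ is at most $1$. It is therefore differentiable; call its derivative $M_*$. Applying Chebyshev's inequality under $G_N$, and Gaussian concentration of the free energies at the fields $h_1$ and $h_1\pm x$ with $x$ small, we find that $\mathbb P(|M(\sigma)-M_*|>\delta)$ is exponentially small for every $\delta>0$.

By (3.6), $|a(\sigma)-\bar V_N(u)|\le K|M(\sigma)-M_*|^{1/2}+o(1)$, uniformly in $u$. Consequently, for some $c=c(\eta)>0$ and large $N$,

$$\mathbb Ee^{xN(a(\sigma)-\bar V_N(u))}\le e^{|x|N\eta/2}+e^{K|x|N-cN}.$$

Together with (3.5), this proves (3.1) for $x_0$ small enough. $\square$

**4. Proof of Theorem 1.** Fix $u\in(-1,1)$. We will compute the right derivative of $\Lambda(\varepsilon,u)$ at $\varepsilon=0$. Given parameters $\pi$ as in (1.10), define

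$$\nu_\pi=\sum_{l=1}^k(m_l-m_{l-1})\delta_{q_l},\qquad\rho_\pi(q)=\frac{\xi'(r_{l+1})-\xi'(r_l)}{\xi'(q_{l+1})-\xi'(q_l)}\quad\text{for }q_l\le q<q_{l+1}.$$

The increments of $\hat Q^l$ are nonnegative definite. Hence $r_l=r_{l+1}$ whenever $q_l=q_{l+1}$, and

$$\rho_\pi\in\mathcal R(u),\qquad r_{\rho_\pi}(q_l)=r_l,\qquad s_{\rho_\pi}\le s_{k+1}.$$

LEMMA 4. *We have*

$$-K\varepsilon^2\le\mathcal L_\varepsilon(\pi)-\mathcal P_1(\nu_\pi)-\varepsilon\mathcal V_{\nu_\pi}(\rho_\pi,\zeta,\lambda)\le K(\lambda)\varepsilon^2,$$

*where $K(\lambda)$ depends on $\pi$ only through $\lambda$.*

PROOF. Write $\nu=\nu_\pi$ and $\rho=\rho_\pi$. Let $Y_l^0$ be the value of $Y_l$ when the term $\varepsilon\Phi^2_\zeta$ is omitted. Then $Y^0_l=\Phi^1_\nu(q_l,h_1+\sum_{l'<l}x_{l'})$. Let $\tilde{\mathbb E}$ now denote the expectation in which the Gaussian variables have density $\prod_{1\le l\le k}\exp m_l(Y^0_{l+1}-Y^0_l)$ and, given them, $S$ is a sign with mean $\tanh(h_1+x)$. Put

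$$f=\Phi^2_\zeta(s_{k+1},h_2+\lambda S+y).$$

The difference $Y_{k+1}-Y^0_{k+1}$ is the logarithm of the average of $e^{\varepsilon f}$ over $S$. For $1\le l\le k$,

$$Y_l-Y^0_l=\frac1{m_l}\log\tilde{\mathbb E}_l\exp m_l(Y_{l+1}-Y^0_{l+1}).$$

Since $0<m_l\le1$, Jensen's inequality at each level gives

$$\varepsilon\tilde{\mathbb E}f\le Y_0-Y_0^0\le\log\tilde{\mathbb E}e^{\varepsilon f}.\tag{4.1}$$

By Girsanov's theorem, under $\tilde{\mathbb E}$ the variables $(x_l)$ and $S$ have the joint law of the increments $X_{q_{l+1}}-X_{q_l}$ of (1.5) and of the sign $S$ in (1.6). Regressing $y_l$ on $x_l$ under the original Gaussian law leaves a residual independent of all the $x_{l'}$. The change of density involves only the $x_{l'}$, so it does not affect the residuals. Therefore, in law,

$$y=\frac{\beta_2}{\beta_1}\int_0^1\rho\,dX+y',$$

where $y'$ is an independent centered Gaussian variable of variance $\beta_2^2(\xi'(s_{k+1})-\xi'(s_\rho))$. Since $\zeta(q)=0$ for $q<s_{k+1}$, averaging $\Phi^2_\zeta(s_{k+1},\cdot+y')$ over $y'$ gives $\Phi^2_\zeta(s_\rho,\cdot)$. Thus $\tilde{\mathbb E}f$ is the first term of (1.6).

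The variable $y$ is the sum of a Gaussian variable of variance at most $\beta_2^2\xi'(1)$ and of a drift bounded by $\beta_1\beta_2\xi'(1)$. By (1.4), $\tilde{\mathbb E}f^2e^{|f|}\le K(\lambda)$. So the right side of (4.1) is at most $\varepsilon\tilde{\mathbb E}f+K(\lambda)\varepsilon^2$.

To conclude, we identify the remaining terms of (1.10):

$$Y^0_0-\frac{\beta_1^2}2\sum_lm_l\Delta_l\theta(q)=\mathcal P_1(\nu),\qquad\sum_lm_l\Delta_l\theta(r)=\int_0^1\nu\,r_\rho\,\rho\,\xi''\,dq,$$

and $0\le\sum_lm_l\Delta_l\theta(s)\le\theta(1)$. $\square$

LEMMA 5. *For all $\nu,\zeta\in\mathcal M$, $\rho\in\mathcal R(u)$ and $\lambda\in\mathbb R$,*

$$\mathcal V_\nu(\rho,\zeta,\lambda)\ge(1-|u|)|\lambda|-K,\tag{4.2}$$

$$|\mathcal V_\nu(\rho,\zeta,\lambda)-\mathcal V_\mu(\rho,\zeta,\lambda)|\le K(1+|\lambda|)\|\nu-\mu\|^{1/2}.\tag{4.3}$$

*Moreover, $\mathcal V_\mu$ is continuous in $(\rho,\zeta)\in L^2(\xi''dq)\times\mathcal M$.*

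PROOF. For any $\rho\in L^2(\xi''dq)$, the Itô isometry and the bound on the drift give

$$\mathbb E\Big|\int_0^1\rho\,dX\Big|\le K\Big(\int_0^1\rho^2\xi''\Big)^{1/2}.\tag{4.4}$$

Inequality (4.2) follows from this and from $\Phi\ge|x|$. By (1.4) and the equation for $\Phi$, the function $\Phi^2_\zeta(q,x)$ is Lipschitz in $(\zeta,q,x)$. The maps $\rho\mapsto s_\rho$ and $\rho\mapsto r_\rho$ are continuous, the latter in the uniform norm. With (4.4), this proves the last assertion.

Let $\delta=\|\nu-\mu\|^{1/2}$. By (1.4), the difference $\Phi^1_\nu-\Phi^1_\mu$ is bounded by $K\delta^2$ and has second derivative in $x$ bounded by $1$. Its first derivative is therefore bounded by $K\delta$. Drive the two diffusions $X^\nu$ and $X^\mu$ by the same Brownian motion. Gronwall's lemma gives $\sup_q|X^\nu_q-X^\mu_q|\le K\delta$, so their drifts differ by at most

$$K\xi''(q)\big(|\nu(q)-\mu(q)|+\delta\big).$$

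By the Cauchy–Schwarz inequality, $|\int\rho\,d(X^\nu-X^\mu)|\le K\delta$, and the third term of (1.6) also changes by at most $K\delta$. The two signs $S$ can be coupled so that they differ with probability at most $K\delta$. Since $\Phi^2_\zeta$ is $1$-Lipschitz in $x$, (4.3) follows. $\square$

PROOF OF THEOREM 1. We first prove that

$$\lim_{\varepsilon\downarrow0}\frac{\Lambda(\varepsilon,u)-\mathcal P_1^*}\varepsilon=V(u).\tag{4.5}$$

For the upper bound, fix $(\rho,\zeta,\lambda)$. The functional (1.6) depends on $\zeta$ only through the values $\zeta(q)$ for $q\geq s_\rho$. By Lemma 5, we may therefore assume that $\zeta$ is finitely supported in $[s_\rho,1]$ and has an atom at $s_\rho$. For $k\ge1$ and $0\le l\le k+1$, take

$$q_l=\frac l{k+1},\qquad r_l=r_\rho(q_l),\qquad\xi'(s_l)=\int_0^{q_l}\rho^2\xi'',$$

and choose the numbers $m_l$ so that $\nu_\pi\to\mu$ as $k\to\infty$. The increments of $\hat Q^l$ are nonnegative definite by the Cauchy–Schwarz inequality. Hence these parameters are admissible in (1.10) when $\varepsilon<\zeta(\{s_\rho\})$.

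The function $\rho_\pi$ is obtained by averaging $\rho$ with respect to $\xi''dq$ over each interval $[q_l,q_{l+1})$. So $\rho_\pi\to\rho$ in $L^2(\xi''dq)$. Letting $k\to\infty$ in Lemma 4 and using Lemma 5, we get

$$\Lambda(\varepsilon,u)\le\mathcal P_1^*+\varepsilon\mathcal V_\mu(\rho,\zeta,\lambda)+K(\lambda)\varepsilon^2.\tag{4.6}$$

Thus the upper limit in (4.5) is at most $V(u)$.

For the lower bound, choose $\pi_\varepsilon$ with $\mathcal L_\varepsilon(\pi_\varepsilon)\le\Lambda(\varepsilon,u)+\varepsilon^2$, and denote the associated objects by $\nu_\varepsilon,\rho_\varepsilon,\zeta_\varepsilon,\lambda_\varepsilon$. Lemma 4 gives

$$\Lambda(\varepsilon,u)-\mathcal P_1^*\ge\big(\mathcal P_1(\nu_\varepsilon)-\mathcal P_1^*\big)+\varepsilon\mathcal V_{\nu_\varepsilon}(\rho_\varepsilon,\zeta_\varepsilon,\lambda_\varepsilon)-K\varepsilon^2.\tag{4.7}$$

By (4.6), the left side is bounded above by a constant times $\varepsilon$. The first term on the right is nonnegative. Hence (4.2) shows that $\lambda_\varepsilon$ stays bounded and that $\mathcal P_1(\nu_\varepsilon)\to\mathcal P_1^*$. The space $\mathcal M$ is compact, and $\mathcal P_1$ is continuous with the unique minimizer $\mu$, so $\nu_\varepsilon\to\mu$. By (4.3),

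$$\mathcal V_{\nu_\varepsilon}(\rho_\varepsilon,\zeta_\varepsilon,\lambda_\varepsilon)\ge V(u)-o(1).$$

Inserting this in (4.7) completes the proof of (4.5).

Now let $u_N\to u$. We have

$$\Lambda_N(\varepsilon,u_N)-\frac1N\mathbb E\log Z_N=\frac1N\mathbb E\log\sum_\sigma G_N(\sigma)e^{\varepsilon NV_N(\sigma,u_N)}.$$

By Jensen's inequality under $G_N$, the right side is at least $\varepsilon\bar V_N(u_N)$. By Jensen's inequality in the disorder and (3.1), it is at most $\varepsilon(\bar V_N(u_N)+\eta)+o(1)$ when $\varepsilon\le x_0(\eta)$. We let $N\to\infty$ using Theorem 2, then $\varepsilon\to0$ using (4.5), and then $\eta\to0$. This gives $\bar V_N(u_N)\to V(u)$.

By Lemma 2 the functions $\bar V_N$ are equicontinuous. So $V$ extends continuously to $[-1,1]$ and the convergence is uniform. Finally, apply (3.1) with $\eta/4$ in place of $\eta$ and with $x=\pm x_0$. Chebyshev's inequality and a union bound over $U_N$ then give (1.8). $\square$

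**5. Proof of Theorem 3.** Let $h_1=h_2=0$ and $\beta=\beta_1\ge1$. The constants $K,K_1,K_2$ below do not depend on $\beta$. We first bound the entropy of $G_N$. Let $\langle\cdot\rangle$ be the average over independent samples from $G_N$, and put $\kappa=\langle1-|R(\sigma,\sigma')|\rangle$. Since $\xi(x)\le\xi(1)|x|$ on $[-1,1]$, integration by parts gives

$$\beta\xi(1)\,\mathbb E\kappa\le\beta\,\mathbb E\big\langle\xi(1)-\xi(R(\sigma,\sigma'))\big\rangle=\frac1N\mathbb E\langle H_N\rangle\le\frac1N\mathbb E\max H_N\le K.$$

Given the disorder, there is $\tau$ with $\langle1-|R(\sigma,\tau)|\rangle\le\kappa$. A sample $\sigma$ is determined by specifying which of $\pm\tau$ is nearer to it and the set of coordinates where it differs from that point. The mean size of this set is at most $\kappa N/2$. By subadditivity and concavity of entropy, the entropy of $G_N$ is at most $\log2+KN\sqrt\kappa$.

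This entropy equals $\log Z_N-\beta\langle H_N\rangle$, which is at least $\log Z_N-\beta\max H_N$. Taking expectations and using Gaussian concentration, we find that, outside an event of exponentially small probability,

$$\log Z_N-\beta\max H_N\le K_1N\beta^{-1/2}.$$

Let $\delta=\beta^{-3/2}$ and $E_\delta=\{\sigma:H_N(\sigma)\ge\max H_N-\delta N\}$. Outside the same event,

$$G_N(\sigma)\ge\exp\big(-(K_1+1)N\beta^{-1/2}\big)\qquad\text{for all }\sigma\in E_\delta.\tag{5.1}$$

Consider the set

$$\mathcal B=\Big\{\sigma:\max_{u\in U_N}|V_N(\sigma,u)-\bar V_N(u)|>K_2\beta^{-1/4}\Big\}.$$

By (3.2), we can choose $K_2$ so that

$$\mathbb EG_N(\mathcal B)\le2(N+1)\exp\big(-(K_1+2)N\beta^{-1/2}\big).$$

By Markov's inequality and (5.1), the sets $\mathcal B$ and $E_\delta$ are disjoint outside an event of exponentially small probability. In that case Theorem 1 gives, for large $N$,

$$\max_{\sigma\in E_\delta}\max_{u\in U_N}|V_N(\sigma,u)-V_\beta(u)|\le2K_2\beta^{-1/4}.\tag{5.2}$$

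A ground state belongs to every $E_\delta$, and $V_N(\sigma,u)$ does not depend on $\beta$. Applying (5.2) at two values $\beta'\ge\beta$ and letting $N\to\infty$, we obtain

$$\sup_u|V_{\beta'}(u)-V_\beta(u)|\le4K_2\beta^{-1/4}.$$

Hence $V_\beta$ converges uniformly to a continuous function $V_\infty$, and $\sup_u|V_\infty(u)-V_\beta(u)|\le4K_2\beta^{-1/4}$. Since $\beta^{-1/4}=\delta^{1/6}$, (5.2) proves the theorem with $K_0=6K_2$. $\square$
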